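\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title[Boundary regularity for the affine Plateau problem]{Boundary regularity for the affine Plateau problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bom}{\overline{\Omega}}

\begin{document}
\begin{abstract}
We study the affine Plateau problem for graphs over uniformly convex domains in dimensions $n\geq 3$. For smooth, uniformly convex data, we prove that the maximizer of the affine area is uniformly convex and is smooth up to the boundary outside a closed set of Minkowski dimension less than $n-1-\frac{2}{n+2}$. When the affine area is replaced by the volume of the Calabi metric, we prove that the first boundary value problem has a solution which is smooth up to the whole boundary. The proofs rest on boundary barriers for the linearized Monge-Amp\`ere operator that require no a priori bound on the Hessian determinant.
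\end{abstract}
\maketitle

\section{Introduction and statement of the main results}
In \cite{TW05}, Trudinger and Wang constructed generalized solutions to the affine Plateau problem of Chern and Calabi. For graphs, this problem asks for a locally uniformly convex function $u$ such that
\begin{equation}\label{eq}
U^{ij}w_{ij}=0,\qquad w=(\det D^2u)^{\theta-1}\quad\text{in }\Omega\subset\R^n,
\end{equation}
\begin{equation}\label{bc}
u=\varphi,\qquad Du=D\varphi\quad\text{on }\p\Omega,
\end{equation}
where $(U^{ij})$ is the cofactor matrix of $D^2u$ and $\theta=\frac1{n+2}$. For any $0<\theta<1$, (\ref{eq}) is the Euler-Lagrange equation of
$$A_\theta(u)=\int_\Omega(\det D^2u)^\theta\,dx,$$
and (\ref{eq})--(\ref{bc}) is called its first boundary value problem. The functional $A_{1/(n+2)}$ is the affine area, and $A_{1/2}$ is the volume of the Calabi metric $u_{ij}dx_idx_j$. Regularity at the boundary in the affine Plateau problem is described as a major open problem in \cite{TW08}; see also \cite{LeNotes}.

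Equation (\ref{eq}) is one of the main reasons for studying the linearized Monge-Amp\`ere operator $U^{ij}\p_{ij}$. The Harnack inequality of Caffarelli-Guti\'errez \cite{CG} and Le's bounds for the Green's function \cite{LeG} show that this operator behaves like the Laplacian on the sections of $u$, provided that $\det D^2u$ is under control. Under (\ref{bc}), however, both boundary conditions fall on $u$ and none on $w$. Thus neither the determinant nor the shape of the sections is known near the boundary. We determine both at every scale, and use this information to prove smoothness at the boundary.

Throughout, $n\geq3$, $\Omega$ is a bounded, smooth, uniformly convex domain, and $\varphi\in C^\infty(\bom)$ has positive definite Hessian on $\bom$. We extend $\varphi$ smoothly to $\R^n$ with $cI\leq D^2\varphi\leq CI$, and write $d(x)=\operatorname{dist}(x,\p\Omega)$. The class of competitors in \cite{TW05} is
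$$\mathcal S=\{u:\R^n\to\R\ \text{ convex},\ u=\varphi\text{ in }\R^n\setminus\Omega\}.$$
On $\mathcal S$, the functional $A_\theta$ is defined using the almost everywhere Hessian.

\subsection{The main results}
Our first theorem includes the affine area.

\begin{theorem}\label{main}
Let $0<\theta<1/n$. Then $A_\theta$ has a unique maximizer $u$ in $\mathcal S$. It belongs to $C^\infty(\Omega)\cap C^1(\bom)$ and solves (\ref{eq})--(\ref{bc}). Moreover:
\begin{itemize}
\item[(i)] There is a closed set $\Sigma\subset\p\Omega$, of upper Minkowski dimension less than $n-1-2\theta$, such that $u\in C^\infty(\bom\setminus\Sigma)$.
\item[(ii)] A point $z\in\p\Omega$ lies outside $\Sigma$ if $\det D^2u$ is bounded near $z$, or if $Du$ is H\"older continuous at $z$ with every exponent less than one.
\item[(iii)] There are $c,C,\gamma>0$ such that $cI\leq D^2u\leq Cd^{\gamma-1}I$ in $\Omega$.
\end{itemize}
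\end{theorem}

For the Calabi volume, there is no exceptional set.

\begin{theorem}\label{half}
Let $\theta=1/2$. Then (\ref{eq})--(\ref{bc}) has a uniformly convex solution $u\in C^\infty(\bom)$.
\end{theorem}

Neither theorem has a smallness assumption, a sign condition on the affine mean curvature of the graph of $\varphi$, or an upper bound on the dimension.

\begin{remark}
The functional $A_{1/2}$ is also the volume of the graph of $Du$ in $\R^n\times\R^n$ with the metric $\sum dx_idy_i$. Thus Theorem \ref{half} gives a smooth, spacelike, Hamiltonian stationary Lagrangian submanifold with the same boundary as the graph of $D\varphi$. This functional is not concave for $n\geq3$, and we make no claim of uniqueness.
\end{remark}

\begin{remark}
We do not know whether $\Sigma$ is always empty, so Theorem \ref{main} falls short of full boundary regularity. The proof reduces this question to a Liouville theorem in a half-space, which we can establish for $\theta=1/2$ (Lemma \ref{liouville}) but not for $\theta<1/n$.
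\end{remark}

\subsection{Previous results}
Trudinger-Wang \cite{TW05} proved that the affine area has a unique maximizer in $\mathcal S$, that it is smooth at interior points near which it is strictly convex, and that it is smooth in $\Omega$ when $n=2$. Zhou \cite{Z} obtained the corresponding two-dimensional interior result for Abreu's equation. The second boundary value problem, in which $u$ and $w$ are prescribed, was solved up to the boundary by Trudinger-Wang \cite{TW08}, Chau-Weinkove \cite{CW} and Le \cite{Le13,Le16}. According to the recent preprints \cite{O1,O2}, the affine Bernstein theorem holds for $3\leq n\leq9$ and fails for $n=10$; we do not use these results. For the case $\theta=1/2$ in Calabi affine geometry, see \cite{SXX}. On the linear side, the question in \cite{LeG} on the gradient of the Green's function was answered by Cui-Gu-Le-Wang-Zhou \cite{CGLWZ}. We know of no earlier result on smoothness at the boundary for (\ref{eq})--(\ref{bc}) with general data when $n\geq3$.

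In Section \ref{sec3}, we construct a solution and show that its boundary sections satisfy two-sided doubling estimates. The barriers there are weighted boundary versions of the interior determinant estimates in \cite[Lemmas 4.1 and 4.2]{TW05}. The main observation in Section \ref{sec4} is that a nonnegative first derivative of $u$, divided by $\sqrt{\det D^2u}$, is a supersolution of the linearized equation. A boundary counterpart of the lower bound for the Green's function in \cite{LeG} then gives uniform convexity. The Liouville theorem for $\theta=1/2$ uses two nonlinear analogues of Miranda's function \cite{M} for the biharmonic equation. In Section \ref{sec5}, we combine the blow-up method of partial regularity theory, as in Evans \cite{E}, with an estimate for tangential third derivatives.

\section{Preliminaries}
We assume $0<\theta\leq1/2$. The positive constants $c,C$ do not depend on boundary points, scales or approximation parameters. We write $X\sim Y$ when $cY\leq X\leq CY$, and $x=(x',x_n)$.

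\subsection{Known estimates}
\begin{theorem}\label{global}
Let $F\in C^\sigma(\bom)$, $0<\sigma<1$, and $0<\lambda\leq F\leq\Lambda$. The convex solution of $\det D^2u=F$ in $\Omega$, $u=\varphi$ on $\p\Omega$, is bounded in $C^{2,\sigma}(\bom)$ in terms of the data \cite[Theorem 1.1]{TW08}. Furthermore, there are $\sigma_1,\sigma_2,C>0$ depending only on $n,\lambda,\Lambda,\Omega,\varphi$ such that:
\begin{itemize}
\item[(a)] $\|u\|_{C^{1,\sigma_1}(\bom)}\leq C$ \textup{(}\cite[Proposition 3.2]{S}, \cite[Proposition 2.6]{LS}\textup{)};
\item[(b)] if $w\in C(\bom)\cap C^2(\Omega)$ and $U^{ij}w_{ij}=0$, then $\|w\|_{C^{\sigma_2}(\bom)}\leq C\|w\|_{C^{\sigma_1}(\p\Omega)}$ \cite[Theorem 1.4]{Le13}.
\end{itemize}
\end{theorem}

\begin{theorem}\label{interior}
Let $u_j$ be smooth convex solutions of (\ref{eq}) in a convex open set $D$. Suppose that $u_j\to u$ locally uniformly and that $\log\det D^2u_j$ is locally uniformly bounded.
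\begin{itemize}
\item[(a)] If the contact set of $u$ with a supporting plane has more than one point, then it has no extreme point in $D$ \cite{C1}.
\item[(b)] If $u$ is strictly convex, then $u_j\to u$ in $C^\infty_{loc}(D)$.
\end{itemize}
\end{theorem}
Part (b) follows from the H\"older estimate in \cite{CG}, the $C^{2,\alpha}$ estimate in \cite{C2} and Schauder theory. We will also use that smooth, locally uniformly convex solutions of (\ref{eq}) are real analytic.

\subsection{The linearized operator and its dual}
For a smooth function $u$ with $D^2u>0$, let $(u^{ij})=(D^2u)^{-1}$ and
$$f=\log\det D^2u,\qquad y=Du,\qquad u^*=x\cdot y-u,$$
$$\nabla A\cdot\nabla B=u^{ij}A_iB_j,\qquad LA=u^{ij}A_{ij},\qquad L^*B=LB-\nabla f\cdot\nabla B.$$
If $B$ is regarded as a function of $y$, then $L^*B=u_{ij}B_{y_iy_j}$ and $\nabla A\cdot\nabla B=D_xA\cdot D_yB$. In particular,
$$Lx_i=L^*y_i=0,\qquad Lu=L^*u^*=n,\qquad D_yu^*=x.$$
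Equation (\ref{eq}) reads $Lf=(1-\theta)|\nabla f|^2$. Hence, at a critical point of $A+B-f$,
\begin{equation}\label{key}
L(A+B-f)=LA-(1-\theta)|\nabla A|^2+L^*B+\theta|\nabla B|^2-(1-2\theta)\nabla A\cdot\nabla B.
\end{equation}
At every point, we also have
\begin{equation}\label{super}
L(Be^{-f/2})=e^{-f/2}\Big(L^*B-\frac{1-2\theta}{4}B|\nabla f|^2\Big).
\end{equation}

\subsection{Adapted coordinates}
Let $\nu$ be the inner unit normal to $\p\Omega$, and let $P_z$ be the tangent plane of $\varphi$ at $z\in\p\Omega$. Let $e(z)$ be the inner unit normal for the scalar product $D^2\varphi(z)$. By {\it adapted coordinates at $z$}, we mean affine coordinates in which $z=0$, $e(z)=e_n$ and $D^2\varphi(0)=I$, with $P_z$ subtracted from all functions. Then $\Omega\subset\{x_n>0\}$. For $\zeta\in\p\Omega$, we have
$$\zeta_n\sim\varphi(\zeta)\sim-P_\zeta(0)\sim|\zeta|^2,\qquad|\varphi_n(\zeta)|\leq C|\zeta|^2.$$
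We can therefore fix $s_0\in(0,1)$ such that
\begin{equation}\label{s0}
s_0\zeta_n\leq\varphi(\zeta)\quad\text{and}\quad P_\zeta(se_n)\leq0\qquad\text{for }\zeta\in\p\Omega,\ 0\leq s\leq s_0.
\end{equation}
We also require that $\{C|x'|^2<x_n<2s_0\}\subset\Omega$, and that $(z,s)\mapsto z+se(z)$, $0\leq s\leq s_0$, parametrizes a collar of $\p\Omega$.

For $u\in\mathcal S$, we set, in adapted coordinates at $z$,
$$a(s)=u(se_n),\qquad m(s)=a(s)/s,\qquad t(s)=2a(s)/s^2,$$
and we also regard $t$ as a function on the collar. The function $m$ is nondecreasing and bounded on $(0,s_0]$.

\begin{lemma}\label{convex}
Let $u\in\mathcal S$. In adapted coordinates,
\begin{equation}\label{box}
0\leq u\leq a(2x_n)+C|x'|^2\ \text{ in }\{x_n\geq0\},\qquad u\geq c\big(|x'|^2+a(x_n/2)\big)\ \text{ in }\bom.
\end{equation}
There is a constant $K$ such that $u^*\geq0$ and $y_n+Ku^*\geq0$ whenever $x\in\Omega$ and $y\in\p u(x)$.
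\end{lemma}
\begin{proof}
We have $u(x',0)=\varphi(x',0)\leq C|x'|^2$. Convexity gives the upper bound, and also $u(x)\geq2a(x_n/2)-C|x'|^2$. In $\bom$, we have $u\geq P_\zeta=\zeta'\cdot x'+O(|\zeta'|^2)$ for $\zeta\in\p\Omega$ near $0$. Taking $\zeta'=cx'$ gives $u\geq c|x'|^2$, and (\ref{box}) follows.

Next, $y\in D\varphi(\bom)$, since otherwise $u$ would be affine on a segment that leaves $\bom$. Thus $y_n\geq-C|y|^2$. If $y_n\leq0$, then $u^*\geq\sup_{\xi_n\leq0}(\xi\cdot y-\varphi(\xi))\geq c|y|^2$. Finally, $u^*\geq-u(0)=0$.
\end{proof}

The {\it $(h,s)$-rescaling} replaces $u$ by $h^{-1}u(h^{1/2}x',sx_n)$. It preserves (\ref{eq}) and multiplies the determinant by $s^2/h$. For $s\leq1$, it also preserves the conclusions of Lemma \ref{convex}.

The next lemma converts a conditional decay estimate into an unconditional one.

\begin{lemma}\label{pigeon}
Let $\omega\geq0$ be nondecreasing on $(0,s_0]$, and let $A\geq2$, $\gamma_0>0$. Suppose that for each $N\geq1$ there is $C_N$ such that $\omega(\tau s)\leq C_N\tau^{\gamma_0}\omega(s)$ for all $\tau\leq1$, whenever $Ns>s_0$ or $\omega(Ns)\geq A\omega(s)$. Then there are $C,\gamma>0$ such that $\omega(\tau s)\leq C\tau^\gamma\omega(s)$ for all $s\leq s_0$ and $\tau\leq1$.
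\end{lemma}
\begin{proof}
Fix $N$ with $N^{\gamma_0}\geq2A$. Call $j$ good if $s_j=s_0N^{-j}$ satisfies one of the two conditions; thus $0$ is good. If $j$ is good and $j+1,\dots,j+i$ are not, then $\omega(s_j)<A^i\omega(s_{j+i})\leq C_N2^{-i}\omega(s_j)$. Hence the gaps between good indices are bounded. At each good $j\geq1$, we have $\omega(s_j)\leq\omega(s_{j-1})/2$.
\end{proof}

\section{Bounding the sections at the boundary}\label{sec3}
This section is devoted to the following result.

\begin{propo}\label{geom}
There is $u\in\mathcal S$ which is a smooth, locally uniformly convex solution of (\ref{eq}) in $\Omega$, and there are $s_1,\gamma\in(0,1)$, such that at every $z\in\p\Omega$, for $0<s\leq s_1$ and $0<\tau\leq1$, we have $m(s)>0$,
\begin{equation}\label{doub}
c\tau^{1/\gamma}m(s)\leq m(\tau s)\leq C\tau^\gamma m(s),
\end{equation}
\begin{equation}\label{dett}
\det D^2u(z+se(z))\sim t(s).
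\end{equation}
\end{propo}

We need three lemmas. The first produces $u$ as a limit of solutions with a penalized boundary condition. The second prevents a jump of the gradient across $\p\Omega$. The third prevents $u$ from staying too close to a tangent plane of $\varphi$.

\begin{lemma}\label{approx}
For each $k\geq1$, there is a uniformly convex solution $u_k\in C^2(\bom)\cap C^\infty(\Omega)$ of (\ref{eq}) with
$$u_k=\varphi,\qquad w_k=\exp(-k\tanh g_k)\quad\text{on }\p\Omega,\qquad\text{where }g_k=\p_\nu(u_k-\varphi).$$
A subsequence converges uniformly on $\bom$ to some $u\in\mathcal S$.
\end{lemma}

We fix this subsequence and its limit $u$, and work in adapted coordinates at an arbitrary boundary point. On compact subsets of $\Omega$, the points $(x,Du_k(x))$ accumulate only on the graph of $\p u$.

\begin{lemma}\label{lower}
There are $A_1\geq2$ and $\alpha,\gamma_0>0$ with the following property. Let $N\geq1$, $s\leq s_0$ and $a(s)>0$. Suppose that $Ns>s_0$ or $m(Ns)\geq A_1m(s)$. After the $(a(s),s)$-rescaling, put $H_k=\p_nu_k-4u_k^*$. Then, for $\delta\in(0,1)$ and all large $k$,
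\begin{equation}\label{lowdet}
\det D^2u_k\geq c_N(H_k-\delta)^\alpha(x_n+\delta)^{-1-\theta}\quad\text{in }\{H_k>\delta\}.
\end{equation}
Moreover, $m(\tau s)\leq C_N\tau^{\gamma_0}m(s)$ for $\tau\leq1$.
\end{lemma}

By Lemma \ref{pigeon}, this proves the upper bound in (\ref{doub}) for all $s\leq s_0$. Consequently, for $0<\mu\leq s_0$, the number
$$S(\mu)=\sup\{s\leq s_0:\ m(s)\leq\mu\}$$
is at least $c\mu^{1/\gamma}$.

\begin{lemma}\label{upper}
There are $A_2\geq2$ and $\alpha,\gamma_0>0$ with the following property. Let $N\geq1$ and $\mu\leq s_0$. Suppose that $N\mu>s_0$ or $S(N\mu)\geq A_2S(\mu)$. After the $(\mu S(\mu),S(\mu))$-rescaling, put $H_k=x_n-u_k$ and $\Theta_k=\p_nu_k+Ku_k^*$. Then, for $\delta\in(0,1)$ and all large $k$,
\begin{equation}\label{updet}
0<\Theta_k+\delta\leq C_N,\qquad\det D^2u_k\leq C_N(\Theta_k+\delta)^{3/2}(H_k-\delta)^{-\alpha}\quad\text{in }\{H_k>\delta\}.
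\end{equation}
Moreover, $S(\lambda\mu)\leq C_N\lambda^{\gamma_0}S(\mu)$ for $\lambda\leq1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{geom}]
After decreasing $\gamma$, Lemmas \ref{upper} and \ref{pigeon} give $S(\lambda\mu)\leq C\lambda^\gamma S(\mu)$. In particular, $S(\mu)\to0$ as $\mu\to0$, so $m>0$. For small $s$, the upper bound in (\ref{doub}) gives $S(2m(s))\sim S(m(s))\sim s$. If $m(\tau s)=\lambda m(s)$, then $\tau s\leq S(\lambda m(s))\leq C\lambda^\gamma s$. This completes the proof of (\ref{doub}).

The hypotheses of Lemmas \ref{lower} and \ref{upper} now hold at all scales with one fixed $N$. Let $x_k\to se_n$. Applying (\ref{lowdet}) at the scale $4s$ and (\ref{updet}) with $\mu=2m(s)$, we find that
$$ct(s)\leq\det D^2u_k(x_k)\leq Ct(s)\quad\text{for large }k.$$
By compactness, $\log w_k$ is bounded uniformly in $k$ on each hypersurface $\{z+se(z):z\in\p\Omega\}$, $0<s\leq s_1$. By the maximum principle, it is locally uniformly bounded in $\Omega$.

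If $u$ were not strictly convex in $\Omega$, then by Theorem \ref{interior}(a), some supporting plane at an interior point would touch $u$ at a point $z\in\p\Omega$. By (\ref{box}) and (\ref{doub}), $u$ is differentiable at $z$, so this plane is $P_z$. This contradicts (\ref{box}) and $m>0$. Theorem \ref{interior}(b) now gives $u_k\to u$ in $C^\infty_{loc}(\Omega)$, and (\ref{dett}) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
{\bf Existence.} Given $w\in C^\sigma(\bom)$ with $e^{-k}\leq w\leq e^k$, solve $\det D^2u=w^{-1/(1-\theta)}$ with $u=\varphi$ on $\p\Omega$. Then solve $U^{ij}\tilde w_{ij}=0$ with boundary values $\exp(-k\tanh\p_\nu(u-\varphi))$. We have $e^{-k}\leq\tilde w\leq e^k$, and Theorem \ref{global} bounds $\tilde w$ in $C^{\sigma_2}(\bom)$ independently of $w$ and $\sigma$. For $\sigma<\sigma_2$, the map $w\mapsto\tilde w$ is continuous with precompact range. By Schauder's theorem, it has a fixed point $w_k$. Linear theory gives $u_k\in C^\infty(\Omega)$ and $w_k\in C^1(\bom)$.

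{\bf Convergence.} We drop $k$ from $g,w,U$, and write $g=g_+-g_-$. The tangential part of $D^2u_k$ on $\p\Omega$ is $D^2\varphi-g\,\mathrm{II}$, where $\mathrm{II}>0$ is the second fundamental form of $\p\Omega$. Its determinant is $U^{\nu\nu}$. Hence $g\leq C$, $U^{\nu\nu}\leq C$ where $g\geq0$, and $U^{\nu\nu}\sim(1+g_-)^{n-1}$ where $g\leq0$. Put
$$I_k=\int_{\p\Omega}(1+g_-)^{n-1}g_-.$$
Suppose $p\in Du_k(\Omega)\setminus D\varphi(\bom)$. Minimizing $\varphi-p\cdot x$ over $\bom$, we find that $p=D\varphi(z)-\rho\nu(z)$ with $z\in\p\Omega$ and $\rho>0$. We must have $\rho<g_-(z)$, for otherwise $z$ would minimize $u_k-p\cdot x$. Therefore
\begin{equation}\label{outside}
|Du_k(\Omega)\setminus D\varphi(\bom)|\leq CI_k.
\end{equation}
As in \cite{CW,Le16}, we multiply the equation by $u_k-\varphi$ and integrate by parts twice:
$$-\int_{\p\Omega}wU^{\nu\nu}g=\int_\Omega wU^{ij}(u_k-\varphi)_{ij}\leq nA_\theta(u_k)\leq C(1+I_k)^\theta.$$
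Since $w\leq1$ where $g\geq0$, and $w\geq1$ where $g\leq0$, we obtain
$$I_k\leq\int_{\p\Omega}w(1+g_-)^{n-1}g_-\leq C(1+I_k)^\theta.$$
Thus both integrals are bounded. As $w\geq e^{k\tanh\delta}$ on $\{g\leq-\delta\}$, it follows that $I_k\to0$.

If $u_k<P_z-\delta$ somewhere, then $Du_k(\Omega)$ contains the ball of radius $c\delta$ about $D\varphi(z)$. By (\ref{outside}), this is impossible for large $k$. Hence $u_k\geq\sup_zP_z-o(1)$. Also, $u_k$ lies below the harmonic extension of $\varphi|_{\p\Omega}$. A subsequence therefore converges uniformly to a convex $u\geq\sup_zP_z$ with $u=\varphi$ on $\p\Omega$. The extension of $u$ by $\varphi$ has a local supporting plane at every point, so it is convex.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
We work in the rescaled variables, so that $a(1)=1$ and $\Omega\supset\{C|x'|^2<x_n<2\}$. Note that $H_k(x)/4$ is the value at $e_n/4$ of the tangent plane of $u_k$ at $x$. Thus $H_k\leq2$ for large $k$.

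{\bf Localization.} Since $u_k\leq C$ on $B_c(e_n/4)$, the inequality $H_k(x)\geq0$ implies $|Du_k(x)|\leq C$ and $u(x)\leq C(1+|x|)$. By (\ref{box}),
$$|x'|^2+a(x_n/2)\leq C_1(1+x_n)\quad\text{in }\{H_k\geq0\},$$
with $C_1\geq1$ independent of $N$. Let $A_1=4C_1$. If $m(N)\geq A_1$, this forces $x_n\leq2N$. If $Ns>s_0$, then $x_n\leq CN$ throughout $\Omega$. In both cases, $|x|\leq C_N$ in $\{H_k\geq0\}$. From now on, $c$ and $C$ may depend on $N$.

{\bf The barrier.} We drop the index $k$. Let $\alpha=\max(n,2/\theta)$ and
$$A=-(1+\theta)\log(x_n+\delta)+\e|x|^2,\qquad B=\alpha\log(H-\delta).$$
To prove (\ref{lowdet}), we bound the maximum of $A+B-f$ over $\bom\cap\{H>\delta\}$. At a boundary point $\zeta$, the tangent plane of $u_k$ is $P_\zeta+g_k\,\nu\cdot(x-\zeta)$ in the original variables. By (\ref{s0}), the condition $H(\zeta)>\delta$ gives a positive lower bound for $g_k(\zeta)$ which is independent of $k$. So $f\to\infty$ uniformly at such points, and $A+B-f\leq0$ there for large $k$.

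Consider an interior maximum, and put $p=\nabla\log(x_n+\delta)$. Since $(1-\theta)(1+\theta)<1$, for small $\e=\e(N)$ we have
$$LA-(1-\theta)|\nabla A|^2\geq c|p|^2+\e\sum u^{ii},\qquad L^*B+\theta|\nabla B|^2\geq\frac\theta2|\nabla B|^2-\frac{4n\alpha}{H-\delta}.$$
From $D_yH=e_n-4x$, we get
$$p\cdot\nabla B\geq\frac{\alpha}{H-\delta}\Big(\frac1{x_n+\delta}-4\Big),\qquad-\nabla A\cdot\nabla B\geq-\frac C{H-\delta}.$$
Inserting these in (\ref{key}) and using $|p|^2+|\nabla B|^2\geq2p\cdot\nabla B$, we obtain
$$\frac c{x_n+\delta}+\e(H-\delta)\sum u^{ii}\leq C.$$
Thus $x_n+\delta\geq c$ and $e^{-f}\leq C(H-\delta)^{-n}$ at the maximum point. Hence $A+B-f\leq C$.

{\bf Decay.} Let $\tau$ be small and $b=a(\tau)>0$, and suppose that $m(8\tau)\leq8m(\tau)$. By (\ref{box}), $0\leq u\leq Cb$ in $\{|x'|\leq\sqrt b,\ 0\leq x_n\leq4\tau\}$. For small $\sigma$, the box
$$R=\{|x'|\leq\sigma\sqrt b,\ \tau\leq x_n\leq2\tau\}$$
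lies in $\Omega$, and all subgradients of $u$ on $R$ satisfy $|y'|\leq C\sqrt b$, $|y_n|\leq Cm(\tau)$ and $0\leq u^*\leq Cb$. Moreover,
$$x_ny_n\geq u-x'\cdot y'\geq b-C\sigma b\geq b/2.$$
Hence $H_k\geq m(\tau)/8$ on $R$ for large $k$. Integrating (\ref{lowdet}) over $R$, with $\delta$ sufficiently small, gives
$$c\,m(\tau)^\alpha\tau^{-\theta}b^{(n-1)/2}\leq|Du_k(R)|\leq Cm(\tau)b^{(n-1)/2}.$$
So $m(\tau)\leq C\tau^{\gamma_0}$ with $\gamma_0=\theta/(\alpha-1)$. We have shown that $m(\tau)\leq\max\{m(8\tau)/8,C\tau^{\gamma_0}\}$ for all small $\tau$. Iteration completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
{\bf Localization.} If $x\in\bom$ and $u(x)\leq6\mu x_n$, then $m(x_n/2)\leq C\mu$ by (\ref{box}). Either $S(\mu)=s_0$ or $m(S(\mu))=\mu$. Thus the upper bound in (\ref{doub}) gives $C_2\geq1$ such that, for every $\mu\leq s_0$,
\begin{equation}\label{cap}
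\bom\cap\{u\leq6\mu x_n\}\subset\{x_n\leq C_2S(\mu),\ |x'|^2\leq C_2\mu S(\mu)\}.
\end{equation}
Let $A_2=4C_2$, and rescale. By (\ref{s0}), $x_n-u\leq0$ on $\p\Omega$. So for large $k$, the set $\{H_k>\delta\}$ lies in a fixed compact subset of $\Omega\cap\{u<x_n\}$.

On $\Omega\cap\{u<x_n\}$, we have $|\p u|\leq C_N$. Indeed, if $N\mu>s_0$, the rescaling and its inverse are bounded in terms of $N$. Otherwise $a(4C_2)\leq4C_2N$, and (\ref{box}), (\ref{cap}) give upper bounds for $|y'|$, $y_n$ and $u^*$, while $y_n\geq-Ku^*$. Together with Lemma \ref{convex}, this proves the first assertion in (\ref{updet}).

{\bf The barrier.} We drop the index $k$. Let $\alpha=\max(4,n,16KnC_2)$ and
$$A=-\alpha\log(H-\delta),\qquad B=\tfrac32\log(\Theta+\delta)-\e|y|^2,\qquad p=\nabla\log(\Theta+\delta).$$
The function $f-A-B$ attains an interior maximum in $\{H>\delta\}$. The three gradient terms in (\ref{key}) add up to at most $\frac12|\nabla B|^2-\frac12|\nabla A|^2$. For small $\e=\e(N)$, we have $\frac12|\nabla B|^2\leq\frac54|p|^2+\e\Delta u$. Hence, at the maximum,
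$$\frac14\big(|\nabla A|^2+|p|^2\big)+\e\Delta u\leq\frac{n\alpha}{H-\delta}+\frac{2Kn}{\Theta+\delta}.$$
Now
$$\nabla H\cdot\nabla\Theta=(e_n-y)\cdot(e_n+Kx)=1+KH-\Theta\geq1-\Theta.$$
Multiplying the previous inequality by $H-\delta\leq C_2$, we obtain
$$\frac{\alpha(1-\Theta)_+}{2(\Theta+\delta)}+\e(H-\delta)\Delta u\leq n\alpha+\frac{\alpha}{8(\Theta+\delta)}.$$
Therefore $\Theta+\delta\geq1/(8n)$ and $e^f\leq C_N(H-\delta)^{-n}$. It follows that $f-A-B\leq C_N$, which proves (\ref{updet}).

{\bf Decay.} Let $\lambda\leq1/12$, $\tau=S(\lambda\mu)/S(\mu)$ and $b=\lambda\tau$. In the rescaled variables, $a(\tau)\leq b$. For $y$ in
$$R^*=\{|y'|\leq\sigma\sqrt b,\ 2\lambda\leq y_n\leq3\lambda\},$$
let $x$ maximize $x\cdot y-u$ over $\bom$. Comparison with $\tau e_n$ gives $u(x)+b\leq3\lambda x_n+\sigma\sqrt b|x'|$. For small $\sigma$, (\ref{box}) then yields $u(x)+b\leq6\lambda x_n$. By (\ref{cap}) with $\lambda\mu$ in place of $\mu$,
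$$x_n\sim\tau,\qquad|x'|^2\leq Cb,\qquad x_n-u\geq c\tau,\qquad y_n+Ku^*\leq C\lambda.$$
In particular, $x$ stays in a compact subset of $\Omega$. For large $k$, the maximizers for $u_k$ satisfy the same bounds, with different constants. Thus (\ref{updet}), with $\delta$ sufficiently small, gives
$$c\lambda b^{(n-1)/2}\leq|R^*|\leq C_N\lambda^{3/2}\tau^{1-\alpha}b^{(n-1)/2}.$$
Hence $\tau\leq C_N\lambda^{1/(2\alpha-2)}$.
\end{proof}

\section{Blow-ups and lower bounds for supersolutions}\label{sec4}
Let $u$ be given by Proposition \ref{geom}. For $z\in\p\Omega$ and small $r>0$, define $\ell=\ell(z,r)$ by $a(\ell)=r^2/2$. In adapted coordinates at $z$, let
$$u_{z,r}(x)=r^{-2}u(rx',\ell x_n).$$
By (\ref{doub}), both $\ell$ and $r^2/\ell$ tend to $0$ as $r\to0$, uniformly in $z$.

Let $\HH$ be the set of locally uniform limits in $\R^n_+=\{x_n>0\}$ of sequences $u_{z_j,r_j}$ with $r_j\to0$. For $v\in\HH$, we write
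$$\eta=v-\tfrac12|x'|^2,\qquad t=2\eta/x_n^2.$$
For $\xi\in\R^{n-1}$ and $r>0$, we define
$$v_{\xi,r}(x)=\tfrac12|x'|^2+r^{-2}\eta(\xi+rx',\ell x_n),\qquad\text{where }\eta(\xi,\ell)=r^2/2.$$
Finally, let
$$q_\lambda=\tfrac12(|x'|^2+\lambda x_n^2),\qquad q=q_1,\qquad E=B_{1/2}(e_n),\qquad\DD(v)=\sup_E|v-q|.$$

\begin{lemma}\label{blow}
Each sequence $u_{z_j,r_j}$ with $r_j\to0$ has a subsequence converging in $C^\infty_{loc}(\R^n_+)$. The set $\HH$ is compact in this topology and invariant under $v\mapsto v_{\xi,r}$. Each $v\in\HH$ solves (\ref{eq}) and has $\eta>0$, and $\eta(\xi,s)/s$ satisfies (\ref{doub}) for all $\xi$ and $s>0$. Moreover,
\begin{equation}\label{shape}
D^2v\sim\operatorname{diag}(1,\dots,1,t),\qquad v_n\sim tx_n,\qquad|D_{x'}\eta|\leq Ct^{1/2}x_n.
\end{equation}
In adapted coordinates, $u$ satisfies (\ref{shape}) at $se_n$ for small $s$, with $D_{x'}u$ in place of $D_{x'}\eta$.
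\end{lemma}

Part (b) of the next lemma says in particular that the Green's function of the linearized operator of $v$ is at least a multiple of $x_n$ near the boundary. It does not require $\det D^2v$ to be bounded there.

\begin{lemma}\label{hopf}
\textup{(a)} The solution $u$ satisfies $t\geq c$ near $\p\Omega$.

\textup{(b)} Let $v\in\HH$ and $R\geq1$. If $Z\geq0$ and $v^{ij}Z_{ij}\leq0$ in $\R^n_+$, then $Z\geq c_Rx_n\inf_EZ$ in $B_R^+$. In particular,
\begin{equation}\label{tbound}
c_R\leq t\leq C_Rx_n^{\gamma-1}\quad\text{in }B_R^+.
\end{equation}
\end{lemma}

By (\ref{doub}), (\ref{shape}) and Lemma \ref{hopf}(a), we have
\begin{equation}\label{hess}
cI\leq D^2u\leq Cd^{\gamma-1}I\quad\text{in }\Omega.
\end{equation}
Thus $u\in C^{1,\gamma}(\bom)$, and (\ref{bc}) holds.

\begin{lemma}\label{smooth}
Let $\Gamma$ be relatively open in $\p\Omega$. If $\sup_{z\in\Gamma}\DD(u_{z,r})\to0$ as $r\to0$, then $u\in C^\infty(\Omega\cup\Gamma)$.
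\end{lemma}

\begin{lemma}\label{liouville}
If $\theta=1/2$, then $\HH=\{q\}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{half}]
By Lemmas \ref{blow} and \ref{liouville}, we can apply Lemma \ref{smooth} with $\Gamma=\p\Omega$. Uniform convexity follows from (\ref{hess}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{blow}]
By (\ref{box}) and (\ref{doub}), a subsequence converges locally uniformly to a convex function $v$ of superlinear growth.

We record the effect of changing the base point. If $|\tilde z-z|\leq Cr$, we can choose adapted coordinates at $\tilde z$ so that the transition map has linear part $I+O(r)$. Let $\xi$ be the rescaled tangential position of $\tilde z$. In the rescaled variables, the transition map and $r^{-2}P_{\tilde z}$ are, on bounded sets,
\begin{equation}\label{change}
x\mapsto x-(\xi,0)+O(\kappa)\quad\text{and}\quad\xi\cdot x'-\tfrac12|\xi|^2+O(\kappa),\qquad\kappa=r+\ell+r^2/\ell.
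\end{equation}
Consequently, the function $r^{-2}a(\ell s)$, with $a$ computed at $\tilde z$, converges to $\eta(\xi,s)$. So $\eta\geq0$, and (\ref{doub}) passes to the limit. Since $v$ grows superlinearly, $\eta(\xi,\cdot)$ is not identically zero. It is therefore positive, and it is $o(s)$ as $s\to0$.

By (\ref{dett}), $\log\det D^2u_{z_j,r_j}$ is now locally uniformly bounded. A supporting plane of $v$ at a boundary point $(\xi,0)$ lies below $\frac12|x'|^2$, so it cannot touch $v$ in $\R^n_+$. Contact sets are compact, so Theorem \ref{interior} gives strict convexity and smooth convergence.

The set $\HH$ is compact because it is a set of limit points, and it is invariant by (\ref{change}). By compactness, (\ref{shape}) holds at $e_n$; here $v_n(e_n)\geq v(e_n)=1/2$. Rescaling gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hopf}]
Fix $0<\e<\gamma$.

{\it Part (a).} Let $d^*$ be the distance from $Du$ to $\p(D\varphi(\Omega))$. In adapted coordinates, this boundary has the form $y_n=O(|y'|^2)$. By (\ref{shape}) and (\ref{doub}), near $\p\Omega$ we have $d^*\sim td$ and $cd^{1/\gamma}\leq d^*\leq Cd^\gamma$. Also,
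$$|\nabla d|^2\geq c/t,\quad|Ld|\leq C(1+1/t),\qquad|\nabla d^*|^2\geq ct,\quad|L^*d^*|\leq C(1+t).$$
Put $B=d^*-(d^*)^{1+\e}$. In a thin collar,
$$L(d+d^{1+\e})\geq c\,\frac{d^\e}{td}-C\Big(1+\frac1t\Big)\geq0,\qquad L^*B\leq-c\,\frac{(td)^\e}{d}+C(1+t)\leq0.$$
By (\ref{super}), $Be^{-f/2}$ is a positive supersolution there. The maximum principle gives $Be^{-f/2}\geq cd$. Since $Be^{-f/2}\sim t^{1/2}d$, we conclude that $t\geq c$.

{\it Part (b).} The upper bound in (\ref{tbound}) follows from (\ref{doub}). On compact subsets of $\R^n_+$, the operator is uniformly elliptic, and the bound for $Z$ follows from the weak Harnack inequality. For $|\xi|\leq R$, the function $x_n+x_n^{1+\e}-|x'-\xi|^2$ is a subsolution in $\{|x'-\xi|<1,\ 0<x_n<c_R\}$, by (\ref{shape}) and $tx_n\leq C_Rx_n^\gamma$. It is nonpositive on the bottom and on the side of this cylinder. Comparison gives the bound for $Z$ on its axis. Finally, (\ref{super}) allows us to take
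\begin{equation}\label{Z}
Z=v_n(\det D^2v)^{-1/2}\sim t^{1/2}x_n,
\end{equation}
which gives the lower bound in (\ref{tbound}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
By Lemma \ref{hopf}(a), we have $\ell\leq Cr$, so $\kappa\leq Cr^\gamma$ in (\ref{change}). Let
$$\omega(z_0,\rho)=\sup\{\DD(u_{z,r}):\ |z-z_0|\leq\rho,\ r\leq\rho\}.$$
We claim that there is $\tau\in(0,1)$ such that, for $z_0$ in a given compact subset of $\Gamma$ and all small $\rho$,
\begin{equation}\label{decay}
\omega(z_0,\tau\rho)\leq\tfrac12\omega(z_0,\rho)+\rho^{\gamma/2}.
\end{equation}
Suppose not. Then there are points $z_{0,j}$, radii $\rho_j\to0$ and functions $u_j=u_{z_j,r_j}$ with $|z_j-z_{0,j}|+r_j=o(\rho_j)$ and
$$\e_j:=\DD(u_j)\geq\tfrac12\omega(z_{0,j},\rho_j)+\rho_j^{\gamma/2}.$$
By hypothesis $\e_j\to0$, and by analyticity $u_j\to q$ in $C^\infty_{loc}(\R^n_+)$. Put $\psi_j=(u_j-q)/\e_j$. These functions solve linear fourth order equations whose operators converge, with smooth convergence of the coefficients, to $\Delta^2$.

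Let $x$ range over a compact subset of $\R^n_+$. For large $j$, we have $\DD\leq2\e_j$ at the base point and scale for which $x$ becomes $e_n$. The errors in (\ref{change}) are $o(\e_j)$. Hence the oscillation of $\psi_j/x_n^2$ over $B_{x_n/4}(x)$ is at most $C$ for large $j$, where $C$ does not depend on the compact set. Since $\psi_j(e_n)=0$, a chain of such balls shows that a subsequence converges in $C^\infty_{loc}$ to a biharmonic function $\psi$ with
$$|\psi|\leq Cx_n^2\big(1+|\log x_n|+\log(1+|x|)\big),\qquad\psi(e_n)=0,\qquad\sup_E|\psi|=1.$$
By interior estimates, $\psi\in W^{2,2}(B_R^+)$ for all $R$, with zero Cauchy data on $\{x_n=0\}$. The boundary estimate for $\Delta^2$ gives $|D^3\psi|\leq CR^{-1}\log R$ in $B_R^+$ for large $R$. Thus $\psi$ is a multiple of $x_n^2$, and so $\psi=0$. This contradiction proves (\ref{decay}).

It follows that $\DD(u_{z,r})\leq Cr^\sigma$ for some $\sigma\in(0,1)$, locally uniformly in $z\in\Gamma$. Hence $t(s)/t(s/2)-1$ decays like a power of $s$. So $t\sim1$ and $\ell\sim r$. Interior estimates for $u_{z,r}-q$ give $|D^3u|\leq Cd^{\sigma-1}$, and thus $u$ is $C^{2,\sigma}$ up to $\Gamma$, locally.

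It remains to bootstrap. Equation (\ref{eq}) can be written as $\p_{ij}(wU^{ij})=0$, and its linearization has principal symbol a nonzero multiple of $(u^{ij}\xi_i\xi_j)^2$. After flattening $\Gamma$, tangential difference quotients of $u-\varphi$ solve linear fourth order equations in divergence form, with $C^\sigma$ coefficients and data and with zero Cauchy data. By the Schauder estimates in \cite[\S9]{ADN}, the tangential derivatives of $u-\varphi$ are $C^{2,\sigma}$. Then $w|_\Gamma$ is $C^{1,\sigma}$, and the equation $\p_i(U^{ij}w_j)=0$ shows that $w$ is $C^{1,\sigma}$ up to $\Gamma$. Solving $\det D^2u=w^{-1/(1-\theta)}$ for the double normal derivative gives $u\in C^{3,\sigma}$. Repeating this argument gives smoothness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{liouville}]
We use the notation of Section 2.2 for $v\in\HH$, and put $\eta^*=v^*-\frac12|y'|^2$. The tangent plane of $v$ at $x\in\R^n_+$ lies strictly below $v$ at $(y',0)$, so $\eta^*>0$. Also,
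\begin{equation}\label{sum}
\eta+\eta^*=x_ny_n-\tfrac12|x'-y'|^2.
\end{equation}
The quantities
$$G=\frac{y_n^2}{2\eta\,e^f},\qquad G^*=\frac{x_n^2\,e^f}{2\eta^*}$$
are invariant under $v\mapsto v_{\xi,r}$. By Lemma \ref{blow}, each attains its supremum over $\HH\times\R^n_+$.

For a positive definite $(n-1)\times(n-1)$ matrix $X$, we have $n-\operatorname{tr}X\leq1-\log\det X\leq1/\det X$. Applying this to the tangential blocks of $(v^{ij})$ and $(v_{ij})$, we get
$$L\eta\leq e^f/v_{nn},\qquad L^*\eta^*\leq e^{-f}/v^{nn}.$$
Since $\nabla\eta\cdot\nabla y_n=y_n$ and $\nabla\eta^*\cdot\nabla x_n=x_n$, the Cauchy-Schwarz inequality gives
$$|\nabla\eta|^2\geq y_n^2/v_{nn},\qquad|\nabla\eta^*|^2\geq x_n^2/v^{nn}.$$
At the maximum of $G$, we use (\ref{key}) with $A=-\log(2\eta)$ and $B=2\log y_n$. As $\theta=1/2$, this gives $|\nabla\eta|^2\leq2\eta L\eta$, and so $G\leq1$. At the maximum of $G^*$, we take $A=-2\log x_n$ and $B=\log(2\eta^*)$. This gives $|\nabla\eta^*|^2\leq2\eta^*L^*\eta^*$, and so $G^*\leq1$.

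Therefore $x_ny_n\leq2\sqrt{\eta\eta^*}\leq\eta+\eta^*$ everywhere. By (\ref{sum}), we have $y'=x'$ and $2\eta=x_n\eta_n$. Since $\eta(e_n)=1/2$, we conclude that $v=q$.
\end{proof}

\section{Flatness and the size of the singular set}\label{sec5}
In this section, $0<\theta<1/n$. We keep the solution $u$ and the notation of Section \ref{sec4}. The first lemma shows that flatness at one scale persists at all smaller scales. The second counts the places where flatness fails. The third shows that failure at all scales forces the determinant to grow.

\begin{lemma}\label{eps}
There is $\e_1>0$ such that $\sup\{\DD(v_{0,r}):v\in\HH,\ \DD(v)\leq\e_1\}\to0$ as $r\to0$.
\end{lemma}

\begin{lemma}\label{count}
There is $d_0<n-1-2\theta$ such that, for $v\in\HH$ and small $r$, an $r$-separated set of points $\xi$ with $|\xi|\leq1$ and $\DD(v_{\xi,r})\geq\e_1$ has at most $Cr^{-d_0}$ elements.
\end{lemma}

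\begin{lemma}\label{grow}
There is $\tau\in(0,1)$ such that, if $v\in\HH$ and $\DD(v_{0,r})\geq\e_1$ for all $r>0$, then $t(\tau e_n)\geq4$.
\end{lemma}

We put $M=(\det D^2u)^\theta(D^2u)^{-1}=wU$, and similarly for $v\in\HH$. The equation becomes $\p_{ij}M^{ij}=0$. By (\ref{shape}) and Lemma \ref{hopf},
\begin{equation}\label{Mbound}
|M|\leq Ct^\theta,\qquad|M\,Dd|\leq C.
\end{equation}
This holds for $u$ near $\p\Omega$, and for $v\in\HH$ on bounded sets, with $d=x_n$.

Let $\psi$ be smooth in the interior, with bounded support, $|\psi|\leq Cd^{1+\gamma}$ and $|D\psi|\leq Cd^\gamma$. Let $\chi_\delta=\chi_0(d/\delta)$, where $\chi_0$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We test the equation with $\chi_\delta\psi$. By (\ref{Mbound}), the terms containing derivatives of $\chi_\delta$ contribute $O(\delta^\gamma)$. Hence
\begin{equation}\label{weak}
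\lim_{\delta\to0}\int\chi_\delta\,M:D^2\psi=0.
\end{equation}

Next, for a positive definite matrix $X$, let $\mathsf M(X)=(\det X)^\theta X^{-1}$. With $V(N)=\min(|N|^2,|N|)$, we have
\begin{equation}\label{mono}
(\mathsf M(X)-\mathsf M(Y)):(Y-X)\geq c(\det X)^\theta\,V\big(X^{-1/2}(Y-X)X^{-1/2}\big).
\end{equation}
To see this, we may assume $X=I$ and $Y=I+N$. Since $\det^\theta$ has negative definite Hessian for $\theta<1/n$, the function $s\mapsto(\mathsf M(I)-\mathsf M(I+sN)):N$ is nondecreasing, and it is at least $cs|N|^2$ when $s|N|\leq1/2$.

\begin{proof}[Proof of Theorem \ref{main}]
{\it Maximality and part (iii).} Let $\bar u\in\mathcal S$. If $\bar u-\varphi\in C_c^\infty(\Omega)$, then concavity and (\ref{weak}) with $\psi=\bar u-u$ give $A_\theta(\bar u)\leq A_\theta(u)$. In general, place the origin in $\Omega$, and let $\psi_\lambda$ be a sufficiently fine mollification of $\lambda^2(\bar u-\varphi)(x/\lambda)$, where $\lambda<1$. For fixed $\e>0$ and $\lambda$ near $1$, the function $\varphi+(1-\e)\psi_\lambda$ is convex and is of the type just considered. Letting $\lambda\to1$ and then $\e\to0$, Fatou's lemma gives $A_\theta(\bar u)\leq A_\theta(u)$.

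If equality holds, strict concavity shows that the two Hessians agree almost everywhere. Since $u\in W^{2,1}_{loc}(\R^n)$ by (\ref{hess}) and (\ref{bc}), the function $\bar u-u$ is then convex. It has compact support, so it vanishes. Thus $u$ is the unique maximizer, and (iii) is (\ref{hess}).

{\it Part (i).} Fix $\tau_1\in(0,1)$ for which the supremum in Lemma \ref{eps} is at most $\e_1/2$. By Lemma \ref{blow}, there is $r_1$ such that
\begin{equation}\label{persist}
\DD(u_{z,r})\leq\e_1,\ r\leq r_1\quad\Longrightarrow\quad\DD(u_{z,\tau_1r})\leq\e_1.
\end{equation}
Define the closed set
$$\Sigma=\{z\in\p\Omega:\ \DD(u_{z,r})\geq\e_1\text{ for all }r\leq r_1\}.$$
If $z_0\notin\Sigma$, there are $r\leq r_1$ and a neighborhood $\Gamma$ of $z_0$ in $\p\Omega$ such that $\DD(u_{z,r})\leq\e_1$ on $\Gamma$. By (\ref{persist}), the same holds at all scales $\tau_1^ir$. Any limit of $u_{z_j,r_j}$ with $z_j\in\Gamma$ and $r_j\to0$ can therefore be written as $v_{0,\rho}$, where $v\in\HH$, $\DD(v)\leq\e_1$ and $\rho$ is arbitrarily small. By Lemma \ref{eps}, this limit is $q$. Lemma \ref{smooth} gives $u\in C^\infty(\bom\setminus\Sigma)$.

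Let $d_0<d_1<n-1-2\theta$, and fix $\tau$ small. We claim that, for small $\rho$ and any $z\in\Sigma$, a $\tau\rho$-separated subset of $\Sigma\cap B_\rho(z)$ has at most $\tau^{-d_1}$ elements. Otherwise, we pass to a limit of $u_{z,C\rho}$ as $\rho\to0$. By (\ref{change}), we obtain $v\in\HH$ and more than $\tau^{-d_1}$ points $\xi$ in the unit ball which are $c\tau$-separated and satisfy $\DD(v_{\xi,c\tau})\geq\e_1$. For small $\tau$, this contradicts Lemma \ref{count}. Iterating the claim, we cover $\Sigma$ by $C\tau^{-id_1}$ balls of radius $C\tau^i$ for each $i$. So its upper Minkowski dimension is at most $d_1$.

{\it Part (ii).} Let $z\in\Sigma$. Lemma \ref{grow} applies to every blow-up at $z$. Hence $t(\tau s)\geq2t(s)$ for all small $s$, and $t(s)\geq cs^{-\sigma}$ for some $\sigma>0$. By (\ref{dett}), $\det D^2u$ is unbounded near $z$. Since $a(s)\geq cs^{2-\sigma}$, $Du$ cannot have a H\"older exponent greater than $1-\sigma$ at $z$.
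\end{proof}

\begin{proof}[Proof of Lemma \ref{eps}]
By a dilation of $v$, we mean $r^{-2}v(rx)$ for some $r>0$. Let
$$\mathcal E(v,r,\lambda)=r^{-n}\int_{B_r^+}V(D^2v-D^2q_\lambda).$$
{\bf Claim.} There are $\tau\in(0,1/4)$ and $\e_0,C_0>0$ as follows. Let $v$ be a dilation of a member of $\HH$, let $\lambda\in[1/2,2]$, and suppose that $\mathcal E(v,1,\lambda)=\e^2\leq\e_0^2$. Then $\mathcal E(v,\tau,\lambda')\leq\e^2/4$ for some $\lambda'$ with $|\lambda'-\lambda|\leq C_0\e$.

By the Poincar\'e inequality and convexity, $t(e_n/2)\sim1$ when $\e_0$ is small. Thus $v$ is obtained from a member of $\HH$ by stretching $x_n$ by a factor comparable to $1$. In particular, (\ref{shape}), (\ref{tbound}) and (\ref{Mbound}) hold in $B_1^+$ with uniform constants.

Let $\lambda'\sim1$ and $\psi=v-q_{\lambda'}$. Since $|M|^2\leq Ct$, we have $|M-\mathsf M(D^2q_{\lambda'})|^2\leq CV(D^2\psi)$. We apply (\ref{weak}) to $\chi^4\psi$, where $\chi$ is a cutoff function between $B_\tau$ and $B_{2\tau}$. By (\ref{mono}) and the Cauchy-Schwarz inequality,
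\begin{equation}\label{cacc}
\int_{B_\tau^+}V(D^2\psi)\leq C\int_{B_{2\tau}^+}\big(\tau^{-2}|D\psi|^2+\tau^{-4}\psi^2\big).
\end{equation}

Now consider $v_j,\lambda_j,\e_j$ as in the claim, with $0<\e_j\to0$ and $\lambda_j\to\lambda$. Let $\psi_j=(v_j-q_{\lambda_j})/\e_j$, extended by zero to $B_1$. Split $D^2\psi_j=F_j+F_j'$ according to whether $\e_j|D^2\psi_j|\leq1$ or not. Then $\|F_j\|_{L^2}\leq1$ and $\|F_j'\|_{L^1}\leq\e_j$. Along a subsequence, $\psi_j\to\psi$ in $W^{1,1}(B_1)$, where $\psi\in W^{2,2}(B_1)$ vanishes in $\{x_n<0\}$.

This convergence holds in $W^{1,2}$. Indeed, the $v_j$ are bounded in $C^{1,\gamma}(B_1^+)$, so $\e_j\|D\psi_j\|_{L^\infty}\to0$. If $\mathcal I$ denotes the Riesz potential of order one on $B_1$, then
$$|D\psi_j|\leq C\mathcal I|F_j|+\min\{C\mathcal I|F_j'|,\ \|D\psi_j\|_{L^\infty}\}.$$
The first term is bounded in $L^p$ for some $p>2$. The square of the $L^2$ norm of the second is at most $C\e_j\|D\psi_j\|_{L^\infty}$, which tends to zero.

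With $X_j=D^2q_{\lambda_j}$ and $N_j=\e_jD^2\psi_j$, we have
$$\mathsf M(D^2v_j)=\mathsf M(X_j)+D\mathsf M(X_j)N_j+O(V(N_j)).$$
Passing to the limit in the equation gives $(\Delta_{x'}+\lambda^{-1}\p_n^2)^2\psi=0$ in $B_1^+$. By boundary regularity, there is $b$ with $|b|\leq C_0$ such that
$$|\psi-\tfrac b2x_n^2|+|x|\,|D(\psi-\tfrac b2x_n^2)|\leq C|x|^3\quad\text{in }B_{1/2}^+.$$
Then (\ref{cacc}) gives $\limsup\e_j^{-2}\mathcal E(v_j,\tau,\lambda_j+b\e_j)\leq C\tau^2$. Choosing $C\tau^2<1/4$ proves the claim by contradiction.

The function $\mathcal E(\cdot,1,1)$ is continuous on $\HH$, by (\ref{shape}), (\ref{tbound}) and dominated convergence. By analyticity, $\DD$ vanishes on $\HH$ only at $q$. So $\mathcal E(v,1,1)$ is as small as we wish when $\DD(v)\leq\e_1$ and $\e_1$ is small. Iterating the claim gives $\lambda_i\in[1/2,2]$ with $\mathcal E(v,\tau^i,\lambda_i)\leq4^{-i}$. Hence, for any sequence of such $v$ and any $r\to0$, every limit of $v_{0,r}$ coincides with some $q_\lambda$ near the origin. By analyticity and the normalization at $e_n$, it equals $q$.
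\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
Fix $\beta<n$ and a small $h>0$. Let $\psi=\eta(\cdot+he_\beta)-\eta$. Let $M^h$ and $t^h$ be the corresponding translates of $M$ and $t$, and put
$$Q=(M-M^h):D^2\psi,\qquad T=\max(t,t^h).$$
At a point of $B_4^+$, let $X$ and $Y$ be the Hessians of $v$ and of its translate, labeled so that $X$ corresponds to the larger value of $t$. Put $\rho=\min(1,|X^{-1/2}(Y-X)X^{-1/2}|)$. By (\ref{mono}), $Q\geq cT^\theta\rho^2$. We also have
$$|M-M^h|\leq CT^\theta\rho,\qquad|(M-M^h)e_n|\leq C\rho.$$
For $\rho\geq1/2$, this is (\ref{Mbound}). For $\rho<1/2$, it follows from (\ref{shape}), $T\geq c$ and the bound $|X^{1/2}(\mathsf M(X)-\mathsf M(Y))X^{1/2}|\leq CT^\theta\rho$. Thus
$$|M-M^h|^2\leq CT^\theta Q,\qquad|(M-M^h)e_n|^2\leq CQ.$$
Let $\chi$ be a cutoff function between $B_2$ and $B_3$. We apply (\ref{weak}) to $\chi^4\psi$, for both $M$ and $M^h$, and subtract. Monotone convergence shows that $\chi^4Q$ is integrable, and the Cauchy-Schwarz inequality gives
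$$\int\chi^4Q\leq C\int_{B_3^+}\Big(\psi_n^2+T^\theta\big(|D_{x'}\psi|^2+\psi^2\big)\Big).$$
By (\ref{shape}), $|\psi|+|D_{x'}\psi|\leq Ch$ and $v_{n\beta}^2\leq Ct$. Since $t$ is integrable by (\ref{tbound}), the right-hand side is at most $Ch^2$. Letting $h\to0$ and using (\ref{mono}) and Fatou's lemma, we obtain
\begin{equation}\label{third}
\int_{B_2^+}J[v]\leq C,\qquad J[v]:=(\det D^2v)^\theta\sum_{\beta<n}v^{ik}v^{jl}v_{\beta ij}v_{\beta kl}.
\end{equation}

Suppose that $J[v]=0$ in $E$. By analyticity, each $v_\beta$ with $\beta<n$ is affine, and the boundary conditions give $v_\beta=x_\beta$. So $\eta$ depends only on $x_n$, and (\ref{eq}) gives $w=b_0+b_1x_n$ with $b_1\geq0$. If $b_1>0$, then $\eta''=w^{-1/(1-\theta)}$ is integrable at infinity, which contradicts superlinear growth. Hence $v=q$. By compactness, it follows that $\int_EJ[v]\geq c$ whenever $v\in\HH$ and $\DD(v)\geq\e_1$.

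For a point $\xi$ as in the lemma, define $\ell$ by $\eta(\xi,\ell)=r^2/2$. By (\ref{tbound}), $cr^{2/(1+\gamma)}\leq\ell\leq Cr$. The image of $E$ under $x\mapsto(\xi+rx',\ell x_n)$ lies in $B_2^+$. Its contribution to (\ref{third}) is
$$r^{n-3+2\theta}\ell^{1-2\theta}\int_EJ[v_{\xi,r}]\geq cr^{d_0},\qquad d_0=n-3+2\theta+\frac{2(1-2\theta)}{1+\gamma}<n-1-2\theta.$$
These images are disjoint for $r$-separated points, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{grow}]
Suppose that the conclusion fails for $v_j\in\HH$ and $\tau_j\to0$. By (\ref{tbound}) at every scale, we have $t_j(s'e_n)\geq ct_j(se_n)$ for $s'\leq s$. Hence $t_j(se_n)\leq C$ for $s\geq\tau_j$, while $t_j\geq c$ in $B_1^+$. Rescaling at the height $\tau_j$ and passing to a limit, we find $v\in\HH$ with
$$t\geq c\ \text{ in }\R^n_+,\qquad t(se_n)\leq C\ \text{ for }s\geq1,\qquad\DD(v_{0,r})\geq\e_1\ \text{ for }r>0.$$
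Let $Z$ be as in (\ref{Z}), and let $b=\inf Z/x_n>0$. Then $Z-bx_n$ is a nonnegative supersolution. Define $\ell$ by $\eta(\ell e_n)=r^2/2$, so that $\ell\sim r$ for $r\geq1$. By Lemma \ref{hopf}(b), applied to $v_{0,r}$, and by the definition of $b$,
$$\inf_{x\in E}\big(\ell^{-1}Z(rx',\ell x_n)-bx_n\big)\to0\quad\text{as }r\to\infty.$$
Let $\bar v$ be a limit of $v_{0,r}$ as $r\to\infty$, and let $\bar Z$ be its function (\ref{Z}). Since $\ell\sim r$, there is $\bar b>0$ such that $\bar Z\geq\bar bx_n$, with equality at a point of $\overline E$. By the strong maximum principle, $\bar Z=\bar bx_n$. As $\theta<1/2$, (\ref{super}) shows that $\det D^2\bar v$ is constant. Then $\bar v_n$ is a multiple of $x_n$, so $\bar v=q$. This contradicts $\DD(\bar v)\geq\e_1$.
\end{proof}

\end{document}
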